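# Kac's walk is an optimal fast Johnson–Lindenstrauss transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Apply $O(d\log d)$ random plane rotations to a vector in $\mathbb R^d$ and keep the first $m$ coordinates. We prove that, outside a data-independent event of polynomially small probability, this map concentrates as well as a Gaussian matrix, up to absolute constants, for every $m\le d$. We obtain Johnson–Lindenstrauss embeddings into $O(\varepsilon^{-2}\log n)$ dimensions for every number of points $n$, restricted isometries with the optimal number of rows for every sparsity, and Gordon's theorem for arbitrary sets with no logarithmic loss. All run in time $O(d\log d)$. Earlier transforms achieved this dimension and running time only when $\log n$, or the sparsity, was at most about $\sqrt d$.

## 1. Introduction

The least squares solver Blendenpik [5] mixes the rows of a matrix by a fast orthogonal transform and then samples them. Ipsen and Wentworth [12] asked how many rows must be kept. For a $d\times n$ matrix with orthonormal columns and coherence $\mu\ge n/d$, they showed that $3d\mu\,\varepsilon^{-2}\log(2n/\delta)$ rows suffice.

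An ideal mixer does better, and not only on subspaces. For $X\subset S^{d-1}$, let $w(X)=\mathbb E\sup_{x\in X}\langle g,x\rangle$ be its Gaussian width. A Gaussian or Haar projection to $O(\varepsilon^{-2}(w(X)^2+\log(2/\delta)))$ dimensions preserves all norms on $X$ up to $1\pm\varepsilon$, with probability $1-\delta$ [9]. Such a projection is slow to apply. The basic question about fast dimension reduction is whether a transform of cost $O(d\log d)$ can do equally well. We show that it can.

### Previous results

**Optimal dimension in a restricted range.** For $n$ points, Ailon and Chazelle [2] obtained dimension $O(\varepsilon^{-2}\log n)$ in time $O(d\log d+\varepsilon^{-2}\log^3n)$. For fixed $\varepsilon$, Ailon and Liberty [3] and Bamberger and Krahmer [6] extended the $O(d\log d)$ range to $\log n$ almost $\sqrt d$. Ailon and Rauhut [4] reached the same threshold for the sparsity in the restricted isometry property (RIP).

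Ailon and Chazelle conjectured that $O(d\log d+\mathrm{poly}(\log n,1/\varepsilon))$ steps of Kac's walk suffice. Jain, Pillai, Sah, Sawhney and Smith [13] confirmed this with a transform of cost
$$O\big(d\log d+\min\{d\log n,\ \varepsilon^{-2}\log^2n\,(\log\log n)^2\log^3d\}\big).$$
This also stops being $O(d\log d)$ near $\log n=\sqrt d$. The recent analyses of Kac-type walks in [8, 18] do not pass that threshold.

**Full range with logarithmic losses.** Subsampled Fourier matrices and their variants [10, 14, 16, 17] work beyond $\sqrt d$, but lose polylogarithmic factors in the dimension. For general symmetric sets, Sun and Xu [19] recently obtained dimension $O(\varepsilon^{-2}w(X)^2\log^4(e+w(X)/\varepsilon))$ at constant failure probability.

For a single subspace, fast maps of optimal dimension are known; see [7, 21, 22]. Those results do not cover general point sets or the RIP.

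### New results

Let $U_T=R_T\cdots R_1$, where the $R_t$ are independent and $R_t$ rotates a uniformly random ordered pair of distinct coordinates by an independent angle $\theta$. We assume that

> the law of $\theta$ is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\theta+\pi/2$, and $\mathbb E\sin^22\theta\ge1/2$.

Uniform $\theta$ gives Kac's walk. A uniform odd multiple of $\pi/4$ gives the symmetric version [13] of the fixed-angle walk proposed in the Blendenpik paper. Let $P_m$ keep the first $m$ coordinates, and set
$$\Phi_m=\sqrt{d/m}\;P_mU_T .$$
Given the rotations, $\Phi_m x$ is computed in place with $O(T)$ arithmetic operations. Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

**Theorem 1.** *Let $d\ge2$, $A\ge1$ and $T\ge CAd\log d$. There is a Borel set $\mathcal G\subset SO(d)$ with $\mathbb P(U_T\in\mathcal G)\ge1-d^{-A}$ such that, for every $1\le m\le d$, every unit vector $x$ and every $\varepsilon>0$,*
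$$\mathbb P\Big(\big|\|\Phi_mx\|-1\big|>\varepsilon\ \Big|\ U_T\in\mathcal G\Big)\le2e^{-c\varepsilon^2m}.$$

**Theorem 2.** *Under the same assumptions, for every $m\le d$, every nonempty $X\subset S^{d-1}$ and every $\delta\in(0,1)$, with probability at least $1-d^{-A}-\delta$,*
$$\sup_{x\in X}\big|\|\Phi_mx\|-1\big|\le C\,\frac{w(X)+\sqrt{\log(2/\delta)}}{\sqrt m}.$$

Standard width estimates give the following sufficient dimensions for distortion $1\pm\varepsilon$. The cost is $O(d\log d)$ in each case, and the only restriction is $m\le d$.

| Data | Dimension $m$ |
|---|---|
| distances among $n$ points | $C\varepsilon^{-2}\log(2n/\delta)$ |
| all $s$-sparse vectors (RIP) | $C\varepsilon^{-2}(s\log(ed/s)+\log(2/\delta))$ |
| an $n$-dimensional subspace | $C\varepsilon^{-2}(n+\log(2/\delta))$ |

In the last case, Blendenpik with the mixer $U_T$ produces a preconditioned matrix of condition number at most $(1+\varepsilon)/(1-\varepsilon)$, by [12, Lemma 2.1].

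Section 7 shows that no product of $o(d\log d)$ plane rotations, however chosen, has these properties for all $m$. It also shows that Kac's walk needs an exceptional event of polynomial probability. The constants in our proof are very large, and we make no claim about practical running times.

### Outline

The main task is to show that $\langle y,Vx\rangle$ has Gaussian tails on the scale $d^{-1/2}$, down to probability $e^{-d}$. Here $V$ is the walk with random signs inserted.

Section 3 replaces the spread-out part of a vector by Gaussian noise after each layer of rotations. What remains is a trajectory confined to few coordinates. Section 4 shows that all confined trajectories decay. This gives a weak tail bound down to probability $\exp(-d/\mathrm{polylog}\,d)$. Section 5 extends the weak bound to probability $e^{-d}$ by an entropy argument. Section 6 multiplies two walks to make the bound sharp, and then samples coordinates.

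## 2. The signed walk

We assume that $d$ exceeds a sufficiently large absolute constant. For bounded $d$, Theorem 1 holds with $\mathcal G=SO(d)$ and small $c$, because $|\|\Phi_mx\|-1|\le\sqrt{d/m}$. Write $\Lambda=\log d$.

A *sign matrix* is a diagonal matrix with independent uniform $\pm1$ entries. The *signed walk* of length $T$ is
$$V=M_T\cdots M_1,\qquad M_t=E_t'R_tE_t,$$
where the sign matrices and rotations are all independent. Its transpose is again a signed walk.

Conjugating $R_t$ by a sign matrix can only change the sign of its angle. Moving all signs to the left therefore gives
$$V=EU_T,\tag{1}$$
where $U_T$ has the law defined above and $E$ is an independent sign matrix.

Call an event $G$, determined by the steps of $V$, **$(k,\delta)$-good** if
$$\mathbb P\big(G\cap\{|\langle y,Vx\rangle|>\delta\}\big)\le e^{-k}\quad\text{for all unit }x,y.$$
An event that is good for a consecutive segment of the walk is good for the whole walk, by conditioning on the other steps. Thus we may always lengthen a walk.

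Call a random orthogonal matrix $\widetilde V$, or its law, **$K$-subgaussian** if
$$\mathbb P\big(|\langle y,\widetilde Vx\rangle|>K\sqrt{k/d}\big)\le e^{-k}\quad\text{for all unit }x,y\text{ and all }k\ge1.$$
This property is preserved by mixtures and by multiplication with independent orthogonal matrices. The core of the paper is the following result.

**Theorem 3.** *There is an absolute constant $K$ such that, for $A\ge1$ and $T\ge CAd\log d$, the law of the signed walk is within total variation distance $d^{-A}$ of a $K$-subgaussian law.*

## 3. Reduction to confined trajectories

For fixed orthogonal matrices $W_1,\dots,W_D$ and an integer $1\le s\le d$, define
$$\kappa_s=\sup\|\Delta_DW_D\Delta_{D-1}\cdots\Delta_1W_1\Delta_0\|.$$
The supremum runs over diagonal matrices $\Delta_\ell$ with entries in $[-1,1]$ and at most $s$ nonzero entries each. The quantity $\kappa_s$ is submultiplicative under concatenation of sequences.

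**Lemma 4.** *Let $V=E_DW_D\cdots E_1W_1E_0$ with independent sign matrices $E_\ell$. For unit $x,y$ and $\lambda\ge0$,*
$$\mathbb Ee^{\lambda\langle y,Vx\rangle}\le\exp\big(\lambda\kappa_s+\lambda^2/(2s)\big).$$

*Proof.* For $z\in\mathbb R^d$, let $\vartheta$ be the $s$-th largest of the $|z_i|$, and set
$$\psi(z)_i=\operatorname{sign}(z_i)\sqrt{(z_i^2-\vartheta^2)_+}.$$
Then $\psi(z)=\Delta z$ for a matrix $\Delta$ as above. Also
$$\|z\|^2-\|\psi(z)\|^2=\sum_i\min(z_i^2,\vartheta^2)\ge s\vartheta^2.$$

The function $u\mapsto\log\cosh\sqrt u$ is $\frac12$-Lipschitz on $[0,\infty)$. Hence, for any unit vector $v$,
$$\prod_i\cosh(\lambda v_iz_i)\le e^{\lambda^2\vartheta^2/2}\prod_i\cosh(\lambda v_i\psi(z)_i).$$
For a sign matrix $E$, these two inequalities give
$$\mathbb E\exp\Big(\lambda\langle v,Ez\rangle-\frac{\lambda^2\|z\|^2}{2s}\Big)\le\mathbb E\exp\Big(\lambda\langle v,E\psi(z)\rangle-\frac{\lambda^2\|\psi(z)\|^2}{2s}\Big).\tag{2}$$

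Put $z_0=x$ and $z_{\ell+1}=W_{\ell+1}E_\ell\psi(z_\ell)$. Put $v_D=y$ and $v_\ell=W_{\ell+1}^{\mathsf T}E_{\ell+1}v_{\ell+1}$. Define
$$Q_\ell=\mathbb E\exp\big(\lambda\langle v_\ell,E_\ell z_\ell\rangle-\lambda^2\|z_\ell\|^2/(2s)\big).$$
The pair $(v_\ell,z_\ell)$ is independent of $E_\ell$, so (2) gives $Q_\ell\le Q_{\ell+1}$ for $\ell<D$. Since $\|\psi(z_D)\|\le\kappa_s$ always, it also gives $Q_D\le e^{\lambda\kappa_s}$. Finally, $Q_0=e^{-\lambda^2/(2s)}\,\mathbb Ee^{\lambda\langle y,Vx\rangle}$. ∎

The variance $1/s$ in this lemma does not grow with the number of layers.

## 4. Confined trajectories decay

### The circuit

View each rotation as a *gate*. The gates acting on a coordinate cut its time line into segments, called *wires*. The first segment is an input wire and the last is an output wire. Two wires enter each gate and two leave it.

A *path* is a sequence of wires $e_0,\dots,e_r$, with $r\ge0$, in which $e_{j-1}$ enters and $e_j$ leaves a common gate. Let $R(e_j,e_{j-1})$ be the corresponding entry of that rotation. The *weight* of the path is $\prod_j|R(e_j,e_{j-1})|$, so a single wire has weight 1. A path is *full* if it runs from an input wire to an output wire.

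The *level* of a gate is the largest number of gates on a path whose last gate it is. Gates of the same level act on disjoint coordinates. If all levels are at most $D$, let $W_\ell$ be the product of the gates of level $\ell$, for $1\le\ell\le D$.

Conditionally on the rotations, the signed walk has the same law as $E_DW_D\cdots W_1E_0$. Indeed, both are the same circuit with an independent uniform sign on every wire.

Fix an integer $b$ with $500\log(b+1)\le b/2$, and set
$$\eta=\frac1{6b},\qquad L_0=\frac{80}\eta,\qquad T_*=\lceil52d\Lambda\rceil,\qquad D=\lfloor500\Lambda\rfloor.$$

**Proposition 5.** *Let $s$ be an integer with $1\le s\le d\Lambda^{-L_0}$. For a circuit of $T_*$ random rotations, with probability at least $1-d^{-c}$, all levels are at most $D$ and $\kappa_s\le(s/d)^{\eta/20}$.*

*Proof.* Put $N=sD$ and $\rho=(N/d)^{\eta/10}$. Then $\rho\le\Lambda^{-7}$.

**Step 1: three likely properties.** For a set $Y$ of gates, a *link* of $Y$ is a wire that enters a gate of $Y$ and is the last wire of a path of weight greater than $\rho$ whose first wire leaves a gate of $Y$. We claim that the following hold with probability at least $1-d^{-c}$.

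* (P1) Every path has at most $D$ gates.
* (P2) Every full path has weight at most $d^{-6}$.
* (P3) Every set of $n$ gates, $1\le n\le N$, has fewer than $(1+\eta)n$ links.

For (P1), consider the sum of $2^{\text{number of gates}}$ over all full paths. A new gate multiplies the contribution of its two coordinates by 4. The expected sum is therefore $d(1+6/d)^{T_*}\le d^{319}$. Every path extends to a full path, and $2^{D+1}\ge d^{346}$. By Markov's inequality, (P1) fails with probability at most $1/d$.

For (P2), consider the sum of the fourth powers of the weights of full paths. A new gate multiplies the contribution of its two coordinates by $\cos^4\theta+\sin^4\theta$, whose mean is at most $3/4$. The expected sum is at most $d(1-\frac1{2d})^{T_*}\le d^{-25}$. So (P2) fails with probability at most $1/d$.

For (P3), fix a set $Y$ of $n$ time indices and reveal the gates in order. Mark a coordinate if its current wire ends a path of weight greater than $\rho$ whose first wire leaves a gate of $Y$. The squared weights of the paths from any one wire to the current wires sum to 1. Hence at most $2n\rho^{-2}$ coordinates are marked at any time.

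The gates of $Y$ make $2n$ coordinate choices, and the links correspond to the choices of marked coordinates. Each choice is marked with conditional probability at most $p=4n/(d\rho^2)\le1$. The probability that (P3) fails for some set of size $n$ is thus at most
$$\binom{T_*}n4^np^{(1+\eta)n}\le\Big[64e\,\frac{T_*}d\,\rho^{-4}\Big(\frac nd\Big)^\eta\Big]^n\le\Big[\frac12\Big(\frac nd\Big)^{\eta/2}\Big]^n.$$
The last step uses $(n/d)^{\eta/2}\le\rho^5$ and $\rho\le\Lambda^{-7}$. The sum over $n$ is at most $2d^{-\eta/2}$, which proves the claim.

The rest of the proof is deterministic. Assume (P1)–(P3), and fix $\Delta_0,\dots,\Delta_D$ as in the definition of $\kappa_s$. Let $\delta_e\in[-1,1]$ be the product of their entries along the wire $e$. Call a gate *active* if $\delta_e\ne0$ for some wire $e$ leaving it. Each level has at most $s$ active gates, so there are at most $N$ in all.

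**Step 2: dismantling the active gates.** Form the undirected multigraph whose vertices are the active gates and whose edges are the wires between them. In an induced subgraph, a *branch vertex* is a vertex of degree at least 3. A *thread* is a walk with distinct edges between two branch vertices, possibly equal, whose interior vertices all have degree 2. A thread is *directed* if its edges, in one of the two orders, form a path of the circuit.

We claim that every nonempty induced subgraph contains one of the following *pieces*:

* (a) a single vertex of degree at most 1;
* (b) a connected component that is a cycle, possibly of length 2;
* (c) the interior of a thread that has at least $2b$ interior vertices and is either not directed or has weight at most $\rho$.

Suppose not. Since (a) and (b) are absent, the edges are partitioned into threads. If there are $\beta\ge1$ branch vertices and $\mu$ threads, then $2\mu\ge3\beta$. Call a thread short if it has fewer than $2b$ interior vertices. Since (c) is absent, every other thread is directed and has weight greater than $\rho$.

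Let $Y$ consist of the branch vertices and the $\iota$ interior vertices of the short threads. Then $|Y|=\beta+\iota\le2b\mu$. Every edge of a short thread is a link of $Y$, and so is the last wire of every other thread. The number of links is therefore at least
$$\mu+\iota\ge|Y|+\mu/3\ge(1+\eta)|Y|.$$
This contradicts (P3) and proves the claim.

Remove pieces one at a time. This partitions the active gates into $\mathcal P_1,\mathcal P_2,\dots$, where $\mathcal P_i$ is a piece of the graph $H_i$ induced on $\bigcup_{j\ge i}\mathcal P_j$. Let $\mathcal F$ be the family of directed threads used in removals of type (c), viewed as paths. They have weight at most $\rho$ and pass through pairwise disjoint sets of gates. Call a path *free* if it contains no member of $\mathcal F$ as a subpath.

**Step 3: at most $d^4$ free full paths use only active gates.** Consider such a path. By (P2) it has at least one gate. List the indices of the pieces that it visits, merging consecutive repetitions.

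This list has no interior local minimum. At such a minimum, the path would enter some $\mathcal P_i$ from a later piece and leave to a later piece, along distinct edges of $H_i$. This is impossible for types (a) and (b). For type (c) the path would traverse the entire thread, which would then belong to $\mathcal F$.

So the list first increases and then decreases. Call a walk with distinct edges *ascending* if the piece index never decreases along it. Our path is determined by its input wire, its output wire, and two ascending walks with fewer than $D$ edges, starting from its first and last gates.

We now count ascending walks from a given gate. In a piece of type (a) there is at most one way to continue. On entering or starting in a piece of type (b) or (c), the walk has two directions to choose from, and is then forced until it leaves the piece.

A walk never leaves a piece of type (b). In a piece of type (c), at least one of the two directions needs more than $b$ steps to leave. At each vertex of these pieces, designate as *exceptional* one direction in which the walk cannot leave within $b$ steps.

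An ascending walk is determined by its start, its length, and the set of steps at which it makes an exceptional choice. Any $b$ consecutive steps contain at most one such choice. The number of ascending walks from a given gate with fewer than $D$ edges is therefore at most
$$D(b+1)^{\lceil D/b\rceil}\le D(b+1)\sqrt d\le d.$$
This gives the bound $d^4$.

**Step 4: summing over paths.** Define a matrix $B$, indexed by wires, by $B_{e',e}=\delta_{e'}R(e',e)$ if $e$ enters and $e'$ leaves a common gate, and $B_{e',e}=0$ otherwise. Then $\|B\|\le1$ and $B^{D+1}=0$. So $\Gamma=\sum_{r=0}^DB^r$ satisfies $\|\Gamma\|\le D+1$.

The entry $\Gamma_{e',e}$ is the sum, over paths from $e$ to $e'$, of the *amplitudes* $\prod_jB_{e_j,e_{j-1}}$. A path with nonzero amplitude uses only active gates. The matrix $\Delta_DW_D\cdots W_1\Delta_0$ is the output–input block of $\Gamma$, multiplied on the right by a diagonal contraction.

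Define $\Gamma'$ like $\Gamma$ but with only free paths, and define $F$ with only the paths in $\mathcal F$. Members of $\mathcal F$ have distinct first wires and distinct last wires, so $\|F\|\le\rho$.

A path that is not free splits uniquely into a free path, the first member of $\mathcal F$ on it, and an arbitrary remaining path. Every such concatenation arises in this way, because members of $\mathcal F$ share no gates. Hence
$$\Gamma=\Gamma'+\Gamma F\Gamma'.$$
Since $(D+1)\rho\le1/2$, this gives $\|\Gamma'\|\le2(D+1)$ and then $\|\Gamma-\Gamma'\|\le2(D+1)^2\rho$.

By Step 3 and (P2), the output–input block of $\Gamma'$ has norm at most $d^4d^{-6}$. Therefore
$$\kappa_s\le2(D+1)^2\rho+d^{-2}\le3(D+1)^3(s/d)^{\eta/10}\le(s/d)^{\eta/20},$$
where the last step uses $(s/d)^{\eta/20}\le\Lambda^{-4}$. ∎

Set $L=3L_0+1$.

**Corollary 6.** *For $1\le k\le d\Lambda^{-L}$, a signed walk of length at least $Cd\Lambda$ has a $(k,4(k/d)^{1/3})$-good event of probability at least $1-d^{-c}$.*

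*Proof.* Take $s=\lceil d^{2/3}k^{1/3}\rceil\le d\Lambda^{-L_0}$. Concatenate $20/\eta$ walks of length $T_*$, and let $G$ be the event that each satisfies the conclusion of Proposition 5. This event depends only on the rotations. On $G$, the concatenated sequence of layers has $\kappa_s\le s/d\le2(k/d)^{1/3}$.

Conditionally on such rotations, Lemma 4 gives
$$\mathbb P\big(|\langle y,Vx\rangle|>\kappa_s+2\sqrt{k/s}\big)\le2e^{-2k}\le e^{-k}.$$
Finally, $\sqrt{k/s}\le(k/d)^{1/3}$. ∎

## 5. Reaching exponentially small probabilities

In Lemma 7 and Proposition 8, fix $k$ with $d\Lambda^{-L}\le k\le d$.

The *atoms* of a signed walk $M_T\cdots M_1$ are the vectors $M_T\cdots M_{t+1}e_i$, where $0\le t\le T$ and $e_i$ is a coordinate vector. Up to sign there are at most $d+2T$ atoms, one for each wire.

We show that a walk turns any vector into a subgaussian part, a shorter remainder, and a combination of far fewer than $k$ atoms.

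**Lemma 7.** *Let $\sigma=k\Lambda^{-1/2}$ and $t_0=\lceil d\Lambda^{3/4}\rceil$. Let $V$ be a signed walk of length $t_0+1$. For each unit $x$ there is a random decomposition $Vx=a+g+r$ with the following properties.*

1. *Always, $\|g\|\le1/5$ and $\|r\|\le49/50$.*
2. *For every unit $y$, $\ \mathbb P\big(|\langle y,g\rangle|>\frac25\sqrt{k/d}\big)\le2e^{-2k}$.*
3. *With probability at least $1-e^{-2k}$, the vector $a$ lies in the span of at most $\sigma$ atoms.*

*Proof.* Let $\operatorname{cut}(z)$ be $z$ with every coordinate satisfying $z_i^2>1/\sigma$ set to zero. Put $z^{(0)}=\operatorname{cut}(x)$ and $z^{(t)}=\operatorname{cut}(M_tz^{(t-1)})$. Each deletion lowers the squared norm by more than $1/\sigma$, so there are at most $\sigma$ deletions in total.

Let $\tau$ be the first time $t$ at which
$$\|z^{(t)}\|^2\le1/2\qquad\text{or}\qquad\|z^{(t)}\|_1\ge\sqrt d/5.$$
We first show that $\mathbb P(\tau>t_0)\le e^{-2k}$.

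Use the potential $H(z)=\sum_iz_i^2\log(dz_i^2)$. It satisfies $H\ge-1$ and $H(z^{(0)})\le\log(d/\sigma)$. Cutting does not increase it, because $\sigma\le d$.

Condition on the first $t$ steps, with $t<\tau$. Write $z=z^{(t)}$ and $Z=H(M_{t+1}z)-H(z)$. Suppose that the next rotation acts on coordinates $i,j$, and put $u=z_i^2+z_j^2$. Write this pair, after the first sign matrix, as $\sqrt u(\cos\alpha,\sin\alpha)$. With $h(p)=-p\log p-(1-p)\log(1-p)$,
$$Z=u\big[h(\cos^2\alpha)-h(\cos^2(\alpha+\theta))\big].$$

We use the elementary bounds $2p(1-p)\le h(p)\le2\sqrt{p(1-p)}$. They say that $\frac12\sin^22\alpha\le h(\cos^2\alpha)\le|\sin2\alpha|$. Our assumptions on $\theta$ give
$$\mathbb E_\theta\sin^2(2\alpha+2\theta)\ge\tfrac12\cos^22\alpha\ge\tfrac12(1-|\sin2\alpha|).$$
Since $u|\sin2\alpha|=2|z_iz_j|$, we obtain $\mathbb E_\theta Z\le\frac52|z_iz_j|-u/4$. Averaging over the pair and using $t<\tau$,
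$$\mathbb EZ\le\frac{5\|z\|_1^2}{2d^2}-\frac{\|z\|^2}{2d}\le\frac1{10d}-\frac1{4d}\le-\frac1{8d}.$$

Also $|Z|\le u\le2/\sigma$, so $\mathbb EZ^2\le4/(\sigma d)$. For $\lambda=\sigma/64$,
$$\mathbb Ee^{\lambda Z}\le1+\lambda\mathbb EZ+\lambda^2\mathbb EZ^2\le e^{-\lambda/(16d)}.$$
Iterating gives $\mathbb E[e^{\lambda H(z^{(t)})}\mathbf 1_{\tau\ge t}]\le(d/\sigma)^\lambda e^{-\lambda t/(16d)}$. Since $\log(d/\sigma)=O(\log\Lambda)$,
$$\mathbb P(\tau>t_0)\le\exp\Big(\lambda\big[1+\log(d/\sigma)-\Lambda^{3/4}/16\big]\Big)\le e^{-ck\Lambda^{1/4}}\le e^{-2k}.$$

We now define the decomposition. If $\tau>t_0$, set $g=r=0$. Otherwise, let $f=0$ if $\|z^{(\tau)}\|^2\le1/2$, and let $f=\operatorname{sign}(z^{(\tau)})/(5\sqrt d)$ if not. In the second case,
$$\|z^{(\tau)}-f\|^2\le1-\tfrac2{25}+\tfrac1{25}\le(49/50)^2,$$
and the final bound also holds in the first case. Put
$$g=M_{t_0+1}\cdots M_{\tau+1}f,\qquad r=M_{t_0+1}\cdots M_{\tau+1}(z^{(\tau)}-f).$$
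In all cases let $a=Vx-g-r$. Property 1 is now clear.

When $\tau\le t_0$, the vector $a$ is the sum of the deleted coordinates, each carried to the end of the walk. This gives property 3.

For property 2, condition on $\tau=t\le t_0$ and on the first $t$ steps. Then $\langle y,g\rangle=\langle v,E_{t+1}f\rangle$, where the unit vector $v$ is independent of the fresh sign matrix $E_{t+1}$. Since $\sum_iv_i^2f_i^2\le1/(25d)$, Hoeffding's inequality gives the claim. ∎

**Proposition 8.** *Let $k'=k\Lambda^{-1/4}$. Suppose that a signed walk of length $T$ has a $(k',\delta)$-good event of probability at least $1-p$. Then a signed walk of length at least $T+2d\Lambda$ has a $\big(k,\,300(\delta+\sqrt{k/d})\big)$-good event of probability at least $1-p-e^{-k'/2}$.*

*Proof.* Put $J=\lfloor\Lambda^{1/8}\rfloor$ and $q=\lceil k\Lambda^{-3/8}\rceil\ge J\sigma$. Let $V_1$ be a signed walk of length $J(t_0+1)\le d\Lambda$.

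Apply Lemma 7 to its $J$ segments in turn, each time to the normalized remainder from the previous segment. Carry all parts to the end of $V_1$ and add them. Since $\sum_{j\ge0}(49/50)^j=50$, we obtain $V_1x=a+g+r$, where always
$$\|g\|\le10,\qquad\|r\|\le(49/50)^J\le\sqrt{k/d},\qquad\|a\|\le12.$$
Except with probability $Je^{-2k}$, the vector $a$ lies in the span of $q$ atoms of $V_1$. Moreover, for every unit vector $v$ independent of $V_1$,
$$\mathbb P\big(|\langle v,g\rangle|>20\sqrt{k/d}\big)\le2Je^{-2k}.\tag{3}$$
Here property 2 is applied to each segment conditionally on all the others.

Now let $V=V_3V_2V_1$ with independent factors. Here $V_3$ is a copy of $V_1$, and $V_2$ has length $T$ and good event $G_2$. Decompose $V_3^{\mathsf T}y=a'+g'+r'$ in the same way.

Choose a $1/4$-net, of size at most $9^q$, in the unit sphere of each span of $q$ atoms of $V_1$. Let $\mathcal N$ be the union of these nets. It depends only on the steps of $V_1$, and
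$$|\mathcal N|\le(27e\,d\Lambda/q)^q\le e^{Cq\log\Lambda}\le e^{k'/4}.$$
Define $\mathcal N'$ likewise from $V_3^{\mathsf T}$. Let
$$G=G_2\cap\{|\langle u',V_2u\rangle|\le\delta\text{ for all }u\in\mathcal N,\ u'\in\mathcal N'\}.$$
This event does not depend on $x$ or $y$. The nets are independent of $V_2$, so a union bound gives $\mathbb P(G^c)\le p+e^{-k'/2}$.

On $G$, the usual net argument gives $|\langle u',V_2u\rangle|\le2\delta$ for all unit vectors $u,u'$ in the respective spans. Write
$$\langle y,Vx\rangle=\langle V_2^{\mathsf T}V_3^{\mathsf T}y,\,g+r\rangle+\langle g'+r',\,V_2a\rangle+\langle a',V_2a\rangle.$$
The vector $V_2^{\mathsf T}V_3^{\mathsf T}y$ is independent of the steps of $V_1$, and $V_2a$ is independent of the steps of $V_3$. So (3) applies to the first two terms.

On $G$, outside an event of probability $6Je^{-2k}\le e^{-k}$, the three terms are bounded in absolute value by $21\sqrt{k/d}$, $\,12\cdot21\sqrt{k/d}$ and $288\delta$. ∎

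**Corollary 9.** *A signed walk of length at least $Cd\Lambda$ has a single event of probability at least $1-d^{-c}$ that is $(k,C(k/d)^{1/3})$-good for every $k\ge1$.*

*Proof.* For any one $k\in[1,d]$, start from Corollary 6 and apply Proposition 8 at most $4L$ times. This is an absolute number of times, and $\sqrt{k/d}\le(k/d)^{1/3}$.

Intersect the resulting events over the $O(\Lambda)$ powers of two in $[1,d]$. For other $k\le d/2$, round up to a power of two. For $k>d/2$ the claim is trivial, since $|\langle y,Vx\rangle|\le1$. ∎

## 6. Proofs of the theorems

For $z\in\mathbb R^d$, let $z_1^*\ge\dots\ge z_d^*$ be the absolute values of its coordinates in decreasing order. Put $\|z\|_{[j]}^2=\sum_{i\le j}(z_i^*)^2$ and $\ell_j=j\log(ed/j)$. For $1\le j\le d$, the sequence $\ell_j$ is increasing and $\ell_j\ge j$.

**Lemma 10.** *Let $z$ be a random vector and $G$ an event. Suppose that $\mathbb P(G\cap\{|\langle y,z\rangle|>K(k/d)^\alpha\})\le e^{-k}$ for all unit $y$ and all $k\ge1$. Then for each $k\ge1$, on $G$ and outside an event of probability $e^{-k}$,*
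$$\|z\|_{[j]}\le2K\big((k+4\ell_j)/d\big)^\alpha\quad\text{for all }j.$$

*Proof.* Take $1/2$-nets in the unit spheres of all $j$-dimensional coordinate subspaces. This gives at most $\binom dj5^j\le e^{3\ell_j}$ unit vectors $y$, and $\|z\|_{[j]}\le2\max_y|\langle y,z\rangle|$. Apply the hypothesis with $k+4\ell_j$ in place of $k$. The total failure probability is at most $\sum_je^{-k-\ell_j}\le e^{-k}$. ∎

The next argument separates large and small coordinates and uses the $\ell_4$ norm, in the spirit of [3, 14].

**Proof of Theorem 3.** Let $V_1,V_2$ be independent walks of length $O(d\Lambda)$, with events $G_1,G_2$ from Corollary 9. Let $E$ be an independent sign matrix. Then $V=V_2^{\mathsf T}EV_1$ has the law of a signed walk. We have $\langle y,Vx\rangle=\langle v,Ez\rangle$, where $z=V_1x$ and $v=V_2y$.

Fix an integer $1\le k\le d$, and apply Lemma 10 with $\alpha=1/3$. On $G_1\cap G_2$, outside an event of probability $2e^{-k}$,
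$$\|z\|_{[j]},\ \|v\|_{[j]}\le C(\ell_j/d)^{1/3}\le C(j/d)^{3/10}\quad\text{for all }j\ge k.$$

Let $I$ be the union of the positions of the $k$ largest coordinates of $z$ and of $v$. These positions contribute at most
$$2\|v\|_{[k]}\|z\|_{[k]}\le C(k/d)^{3/5}\le C\sqrt{k/d}$$
to $|\langle v,Ez\rangle|$. For the other positions, $z_j^*\le\|z\|_{[j]}/\sqrt j$ gives
$$\sum_{i\notin I}z_i^4\le Cd^{-6/5}\sum_{j\le d}j^{-4/5}\le C/d,$$
and likewise for $v$. By Cauchy–Schwarz, $\sum_{i\notin I}v_i^2z_i^2\le C/d$. Hoeffding's inequality for $E$ now yields
$$\mathbb P\big(G_1\cap G_2\cap\{|\langle y,Vx\rangle|>C\sqrt{k/d}\}\big)\le4e^{-k}.$$
This also holds trivially for $k>d$. Replacing a real $k\ge1$ by $\lceil k\rceil+3$, we see that the law $\nu$ of $V$ conditioned on $G_1\cap G_2$ is $K$-subgaussian for an absolute $K$.

So a walk of length $O(d\Lambda)$ has law $(1-p)\nu+p\nu'$ for some law $\nu'$, with $p\le d^{-c}$. In a product of $\lceil A/c\rceil$ independent copies, at least one factor is drawn from $\nu$, except with probability $d^{-A}$. Conditionally on any such choice of components, the product is $K$-subgaussian. Further independent steps preserve this. ∎

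**Lemma 11.** *Let $\widetilde V$ be $K$-subgaussian, with $K$ absolute, and let $\Pi$ be an independent uniform permutation matrix. Then for all $m\le d$, unit $x$ and $\varepsilon>0$,*
$$\mathbb P\Big(\big|\sqrt{d/m}\,\|P_m\Pi\widetilde Vx\|-1\big|>\varepsilon\Big)\le Ce^{-c\varepsilon^2m}.$$

*Proof.* Let $z=\sqrt d\,\widetilde Vx$ and $k\ge1$. By Lemma 10, except with probability $e^{-k}$, we have $\|z\|_{[j]}^2\le4K^2(k+4\ell_j)$ for all $j$. Fix such a $z$.

Let $j_0$ be the number of indices $j\le d$ with $\ell_j<k$, and let $I$ be the positions of the $j_0$ largest coordinates. Then
$$\sum_{i\in I}z_i^2\le20K^2k,\qquad(z_j^*)^2\le20K^2\log(ed/j)\quad\text{for }j>j_0.$$
The numbers $\xi_i=z_i^2\mathbf 1_{i\notin I}$ therefore satisfy
$$\frac1d\sum_i\exp\Big(\frac{\xi_i}{40K^2}\Big)\le\frac1d\sum_j\sqrt{ed/j}\le2\sqrt e.$$
Thus a uniformly chosen $\xi_i$ is subexponential with an absolute constant.

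Let $S$ be the uniform $m$-subset selected by $P_m\Pi$. By Hoeffding's comparison [11, Theorem 4], the moment generating function of a sum sampled without replacement is at most that of the sum sampled with replacement. Bernstein's inequality hence gives, except with probability $2e^{-k}$,
$$\Big|\sum_{i\in S}\xi_i-\frac md\sum_i\xi_i\Big|\le C(\sqrt{mk}+k).$$

Restoring the coordinates in $I$ and using $\|z\|^2=d$, we get $|\|z_S\|^2-m|\le C(\sqrt{mk}+k)$. This implies $|\|z_S\|-\sqrt m|\le C\sqrt k$. Take $k=c\varepsilon^2m$. If that number is less than 1, the claim is trivial. ∎

To pass from random coordinates to the first $m$, we use a symmetry result of Jain et al. It follows from the explicit bound in [13, Lemma 2.4 of the arXiv version], which covers every angle law with our two invariances.

> *Let $\Sigma$ be a uniform signed permutation matrix of determinant 1, and let $E^+$ be a uniform diagonal $\pm1$ matrix of determinant 1, with $\Sigma,E^+,U_T$ independent. If $d\ge10$, $A\ge1$ and $T\ge CAd\log d$, then the laws of $U_T$ and $\Sigma U_TE^+$ are within total variation distance $d^{-A}$.*

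**Proof of Theorem 1.** Let $V=EU_T$ as in (1). Apply the symmetry result and Theorem 3 with $A+2$ in place of $A$.

The matrices $E\Sigma$ and $\Pi E$ have the same law. So $V$ is within total variation distance $d^{-A-2}$ of $\Pi VE^+$. It is therefore within $d^{-A}/2$ of $V^*=\Pi\widetilde V$, where $\widetilde V$ is $K$-subgaussian and independent of $\Pi$. Couple $V^*$ to $(U_T,V)$ so that $\mathbb P(V\ne V^*)\le d^{-A}/2$, and define
$$\mathcal G=\{U:\ \mathbb P(V=V^*\mid U_T=U)\ge1/2\}.$$
Markov's inequality gives $\mathbb P(U_T\notin\mathcal G)\le d^{-A}$.

For given $m,x,\varepsilon$, let $\mathcal B$ be the set of orthogonal matrices $U$ with $|\sqrt{d/m}\,\|P_mUx\|-1|>\varepsilon$. Changing the signs of rows preserves $\mathcal B$, so $U_T\in\mathcal B$ exactly when $V\in\mathcal B$. By Lemma 11,
$$\mathbb P(U_T\in\mathcal G\cap\mathcal B)\le2\,\mathbb P(V=V^*,\ U_T\in\mathcal B)\le2\,\mathbb P(V^*\in\mathcal B)\le Ce^{-c\varepsilon^2m}.$$
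Divide by $\mathbb P(U_T\in\mathcal G)\ge1/2$. Since probabilities are at most 1, decreasing $c$ reduces the prefactor to 2. ∎

**Proof of Theorem 2.** We follow the increment method of [15]. Condition on $U_T\in\mathcal G$, and write $\Phi=\Phi_m$ and $Z_x=\|\Phi x\|-1$. We claim that, for unit $x,y$ and $t>0$,
$$\mathbb P\big(|Z_x-Z_y|>8t\|x-y\|\big)\le6e^{-cmt^2}.\tag{4}$$
We may assume $x\ne\pm y$. Then $p=(x-y)/\|x-y\|$ and $q=(x+y)/\|x+y\|$ are orthonormal.

Suppose $t\le1/2$. Apply Theorem 1 with $\varepsilon=t$ to $x$ and to $(p\pm q)/\sqrt2$. Outside the three failure events, $\|\Phi x\|\ge1/2$, and polarization gives $|\langle\Phi p,\Phi q\rangle|\le2t$. Then
$$|Z_x-Z_y|=\frac{\|x-y\|\,\|x+y\|\,|\langle\Phi p,\Phi q\rangle|}{\|\Phi x\|+\|\Phi y\|}\le8t\|x-y\|.$$

Suppose $t>1/2$. Apply Theorem 1 to $p$. Outside its failure event, $|Z_x-Z_y|\le(1+t)\|x-y\|\le3t\|x-y\|$. This proves (4).

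Talagrand's majorizing measure theorem has the following tail form [15; 20, §§8.5–8.6]. If $\|Z_x-Z_y\|_{\psi_2}\le M\|x-y\|$ on $X$, then with probability at least $1-2e^{-u^2}$,
$$\sup_{x,y\in X}|Z_x-Z_y|\le CM\big(w(X)+u\operatorname{diam}X\big).$$
By (4), this applies with $M=C/\sqrt m$. Take $u=\sqrt{\log(4/\delta)}$, and bound $Z_{x_0}$ at one point $x_0\in X$ by Theorem 1 with failure probability $\delta/2$. Removing the conditioning adds $d^{-A}$ to the failure probability. ∎

## 7. Optimality

**The exceptional event is necessary.** With probability $(1-2/d)^T$ the last coordinate is never rotated, and then $\Phi_me_d=0$ for all $m<d$. For $T=O(d\log d)$ this probability is $d^{-O(1)}$.

**The number of rotations is optimal.** Theorem 2 gives the hypothesis of the next proposition with $s=\lfloor cd\rfloor$ and $T=O(d\log d)$. The proposition shows that every product of plane rotations needs $\Omega(d\log d)$ factors to do the same. Its proof uses Ailon's matrix entropy [1].

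**Proposition 12.** *Let $d$ be even and $2\le s\le d$. Let $U$ be any product of $T$ rotations in coordinate planes, and put $\Phi=\sqrt2P_{d/2}U$. If $|\|\Phi x\|^2-1|\le1/2$ for all $s$-sparse unit vectors $x$, then $T\ge\frac3{16}d\log_2s$.*

*Proof.* We have $Z:=\Phi^{\mathsf T}\Phi-I=U^{\mathsf T}Z_0U$, where $Z_0$ is diagonal with entries $\pm1$. So $Z$ is orthogonal. By hypothesis, its $s\times s$ principal submatrices have norm at most $1/2$.

In each column, the diagonal entry and the $s-1$ largest other entries thus have squared sum at most $1/4$. The remaining entries have squared sum at least $3/4$, and each has square at most $1/(4(s-1))\le1/s$. Hence
$$\operatorname{Ent}(Z):=-\sum_{i,j}Z_{ij}^2\log_2Z_{ij}^2\ge\tfrac34d\log_2s.$$

Rotating a pair of entries $(a,a')$ changes their contribution to $\operatorname{Ent}$ by at most $a^2+a'^2$. Multiplying an orthogonal matrix on either side by one plane rotation therefore changes $\operatorname{Ent}$ by at most 2. Since $\operatorname{Ent}(Z_0)=0$, we get $\operatorname{Ent}(Z)\le4T$. ∎
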